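# Tight Approximability of Uniform Decision Trees, Scenario Submodular Cover, and Correlated Pandora's Box

Claude

*Autonomous unpublished manuscript*

## Abstract

Uniform Decision Tree asks for an adaptive sequence of tests that identifies one of $m$ equally likely hypotheses at minimum expected cost. Whether it has a constant-factor approximation is a long-standing open problem. We prove that every constant factor is NP-hard. Under the randomized Exponential Time Hypothesis, we determine the best polynomial-time ratio up to constants. It is

- $\Theta(\log m/\log\log m)$ for binary unit-cost tests;
- $\Theta(\log m/\log\log^* m)$ for multiway unit-cost tests;
- $\Theta(\log m)$ for tests with costs.

The upper bound in the second case is also new. The lower bounds extend to Pandora's Box with correlated values. We also show that Scenario Submodular Cover has no $o(\log m)$-approximation even with goal value $Q=1$. The $O(\log Qm)$ ratio of Grammel, Hellerstein, Kletenik and Lin is therefore optimal in each parameter separately.

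## 1. Introduction

Logarithms are base 2, and $\log^* x$ is the number of applications of $\log$ needed to bring $x$ to at most 1.

### 1.1 The problems

In **Uniform Decision Tree (UDT)** there are $m\ge2$ equally likely hypotheses and a list of tests. A test has a positive cost and is a function on the hypotheses, given by its table. Its *arity* is its number of outcomes. Every two hypotheses are separated by some test. We seek a decision tree that identifies the hypothesis at minimum expected cost, denoted OPT.

In **Scenario Submodular Cover** [GHKL], items have costs and unknown states. The state vector is drawn from an explicit weighted list of $m$ scenarios. We inspect items adaptively until an integer-valued monotone submodular function of the observations reaches its goal value $Q$, and we minimize expected cost. The function equals $Q$ on every complete state vector.

In **correlated Pandora's Box** [CGMT], boxes have opening costs, and their values are drawn from an explicit list of $m$ scenarios. We open boxes adaptively and may stop at any time. We minimize the expectation of the opening cost plus the smallest value seen. The benchmark is the best fully adaptive strategy.

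### 1.2 Previous results

For independent items, submodular cover has an $O(\log Q)$-approximation (see [ACN]). For scenarios, Grammel et al. [GHKL] obtained $O(\log Q+\log m)$, which Navidi, Kambadur and Nagarajan [NKN] extended to a more general model. Set Cover forces the $\log Q$ term even when $m=1$ [DS]. It was not known whether correlation forces the additional $\log m$.

UDT is the classical form of this question.

- It is NP-hard [HR] and has $O(\log m)$-approximations in all variants [KPB, AH, CPRS, GNR].
- For unit costs, Li, Liang and Mussmann [LLM] proved the ratio $O(\log m/\log \mathrm{OPT})$. This is $O(\log m/\log\log m)$ for binary tests. They also gave an $O(1/\alpha)$-approximation in time $2^{\tilde O(m^\alpha)}$.
- The best hardness factor was $4-\varepsilon$, due to Chakaravarthy et al. [CPRAM], who asked to close the gap. Their $\Omega(\log m)$ hardness needs a highly non-uniform prior.

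See [ZN, Sz] for recent accounts.

Chawla et al. [CGMT] gave an $O(\log m)$-approximation for correlated Pandora's Box. They showed that a constant factor for it is equivalent to a constant factor for UDT, and left both open. Against the weaker benchmark of fixed-order strategies, the optimal ratio is 4 [BHZ].

### 1.3 New results

**Theorem 1.** It is NP-hard to approximate UDT within any constant factor, even with binary unit-cost tests.

By the subexponential algorithm of [LLM], no superconstant factor is NP-hard for unit costs unless the Exponential Time Hypothesis (ETH) fails. For the tight bounds we use the following assumption.

**Clique Hypothesis.** There is no constant $c$ such that, for every fixed $k$, $k$-Clique on $n$-vertex graphs has a bounded-error randomized algorithm running in time $O(n^c)$.

This is a form of $\mathrm{FPT}\ne\mathrm{W}[1]$, and it follows from randomized ETH [CHKX].

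**Theorem 2.** Let $B=B(m)\in\{2,\dots,m\}$ be computable in time polynomial in $m$, and put
$$q=\lceil\log_B m\rceil+\log^* m .$$
Consider UDT with unit-cost tests of arity at most $B$.

1. The greedy algorithm that always chooses a test of maximum outcome entropy has ratio $O(\log m/\log q)$.
2. Under the Clique Hypothesis, no randomized polynomial-time algorithm has ratio $o(\log m/\log q)$.

The threshold is thus $\log m/\log\log m$ for binary tests and $\log m/\log\log^* m$ for unrestricted tests. The familiar information-gain heuristic attains it at every arity.

**Theorem 3.** Under the Clique Hypothesis, UDT with costs has no randomized polynomial-time $o(\log m)$-approximation. This holds for binary tests whose costs differ by a factor of at most $2\log m$.

**Theorem 4.** The lower bounds of Theorems 1–3 hold for correlated Pandora's Box with equally likely scenarios. Those of Theorems 1 and 3 hold for Scenario Submodular Cover with $Q=1$, two states and unit weights.

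In particular, the $O(\log Qm)$ ratio of [GHKL] and the $O(\log m)$ ratio of [CGMT] for general costs are optimal.

### 1.4 Ideas

The tight instances consist of levels of locked cells. Guessing the key of a cell yields very little information per unit cost. If a given graph has a $k$-clique, then a hidden constant-size set of cells at each level reveals the keys of the corresponding cells at the next level. If it has no clique, guessing is essentially the only option. Key lengths can grow exponentially from one level to the next, which explains the $\log^* m$.

The hidden set is a short linear dependency. To construct it we combine Lin's random threshold construction [Lin] with the Vandermonde gadget of Bhattacharyya et al. [B+]. A sharper soundness analysis gives a gap polynomial in the input size. Koch, Strassle and Tan used products of set cover instances [KST1] and hidden sparse parities [KST2] to prove hardness for the different problem of PAC learning decision trees. Our reductions draw on both ideas.

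## 2. Identification and search

Suppose some binary tests of a UDT instance are designated *prize tests*, and every hypothesis makes some prize test return 1. The **search problem** is to observe a 1 on a prize test at minimum expected cost. It is a special case of Min-Sum Set Cover with Feedback [CGMT].

Each of our reductions establishes the same gap for identification and for search. Theorem 4 therefore follows from the next lemma.

**Lemma 5.** A search instance can be converted, with the same $m$ and the same optimum, into

- a Pandora's Box instance with the same costs and arities;
- a Scenario Submodular Cover instance with $Q=1$, unit weights and the same set of outcomes.

Solutions convert back at no greater cost.

*Proof.* Let $\Lambda$ be the total cost of all tests, and number the outcomes $0,1,\dots$.

For Pandora's Box, make each test a box. Outcome 1 of a prize test has value 0, and every other outcome $o$ has value $\Lambda+o$. Stopping without a prize is no better than opening all remaining boxes.

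For Scenario Submodular Cover, make each test an item. Add a fallback item of cost $\Lambda$ whose state is 0 in every scenario. The utility is 1 if a prize has been observed or the fallback item has been inspected, and 0 otherwise. It is monotone and submodular, and equals 1 on every complete state vector. A search strategy extends to vectors outside the sample by using the fallback item. On the sample, using the fallback item is no better than performing all remaining tests. ∎

The cost of a strategy can be computed by running it on all $m$ hypotheses. A randomized algorithm is required to achieve its ratio with probability at least $2/3$. By Markov's inequality, our lower bounds also cover guarantees in expectation.

## 3. Every constant factor is NP-hard

We use the following consequence of the hardness theorem of Feige, Lovász and Tetali [FLT].

**Fact.** For every integer $C\ge1$ there is $\delta>0$ such that, given a set system on a universe $U$ and an integer $t$, it is NP-hard to distinguish these cases:

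- *Yes:* some $t$ sets cover $U$.
- *No:* every collection of at most $Ct$ sets leaves at least $\delta|U|$ elements uncovered.

Their theorem gives uncovered fraction $(1-1/t)^{Ct}-\varepsilon$ for any fixed $\varepsilon>0$.

We may assume $t\ge\log(2|U|)$. To arrange this, take $|U|$ disjoint copies of an instance for the constant $2C$, and multiply $t$ by $|U|$. In the No case at least half the copies receive at most $2C$ times the original $t$ sets, so $\delta$ only halves.

**Proof of Theorem 1.** Let $L$ be a large multiple of 12, depending only on $C$ and $\delta$. The hypotheses are all tuples
$$(u_1,\dots,u_L,\ \beta,\ z,\ y)\in U^L\times\{0,1\}^L\times[t]\times\{0,1\}.$$
Thus $m=2t(2|U|)^L$. Give the hypotheses distinct names of $\lceil\log m\rceil\le Lt+2t$ bits. Call $(\beta,z)$ the *address* of the hypothesis. There are two kinds of binary unit-cost tests.

- *Set tests.* For each $i\in[L]$ and each set $A$ of the system, ask whether $\beta_i=1$ and $u_i\in A$.
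- *Address tests.* For each address $\alpha$, ask whether the address is $\alpha$. This is a prize test. Also, for each bit position, ask whether the address is $\alpha$ and that bit of the name is 1. All these tests are said to *name* $\alpha$.

The instance has polynomial size.

*Yes case.* Using the cover, $Lt$ set tests determine $\beta$. At most $t$ prize tests then find the address and a prize, and $\lceil\log m\rceil$ more tests read the name. The cost is at most $5Lt$.

*No case.* On every hypothesis, a valid strategy must perform a test naming the true address. For search this is immediate. For identification, no other test separates two hypotheses that differ only in $y$.

Put $T=CLt/4$. Run the strategy on a random hypothesis for at most $T$ steps, answering set tests truthfully and all address tests with 0. Stop early at a leaf or a missing branch. This run selects the same tests as the true run, up to and including the first test that names the true address.

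Condition on the transcript of this run. Each set-test answer constrains a single pair $(u_i,\beta_i)$. Hence these pairs and $z$ remain independent, and $z$ remains uniform.

Call $i$ *uncertain* if it received at most $Ct$ set tests, all answered 0. The tested sets then leave a fraction $\gamma\in[\delta,1]$ of $U$ uncovered, so $\beta_i=1$ has conditional probability $\gamma/(1+\gamma)$. Each value of $\beta_i$ therefore has conditional probability at most $1/(1+\delta)$.

At most $L/4$ coordinates receive more than $Ct$ tests. For large $L$, with probability at least $0.9$, at least $L/3$ coordinates have $\beta_i=0$. In that event at least $L/12$ coordinates are uncertain. Given any transcript with that many uncertain coordinates, each address has probability at most $(1+\delta)^{-L/12}/t$.

So the true address is named within $T$ steps with probability at most
$$0.1+\frac{CL}{4}(1+\delta)^{-L/12}\le\frac12$$
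for large $L$. The expected cost is at least $T/2=CLt/8$.

The gap is $C/40$, and $C$ is arbitrary. ∎

## 4. Hiding a short linear dependency

In Sections 4–6, $k\ge3$ is fixed and $n\to\infty$. Constants in $O_k$ and $\Omega_k$ may depend on $k$. Put
$$\ell=\binom k2,\qquad H=2k(k+1),\qquad K=\ell H,\qquad D=\lfloor n^{1/(3H)}\rfloor .$$

**Lemma 6.** There is a randomized algorithm that, given an $n$-vertex graph $G$, outputs a field $F$ of characteristic 2 and size $O_k(n^2)$, and vectors $v_1,\dots,v_N$ in a space $V$ over $F$. It runs in time $O_k(n^c)$ for an absolute constant $c$, and has these properties.

- **(Y)** If $G$ has a $k$-clique, then with probability at least $0.9$ there are $I\subseteq[N]$ of size $K$ and nonzero $\lambda_i\in F$ with $\sum_{i\in I}\lambda_iv_i=0$.
- **(N)** If $G$ has no $k$-clique, then with probability $1-o(1)$ every subfamily of at most $D$ of the vectors is linearly independent.

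*Proof.* Let $p=2^{-\lceil(\log n)/k\rceil}\le n^{-1/k}$ and $M=2Hp^{-k}=O_k(n)$. Choose vertex sets $U_1,\dots,U_M$ by putting each vertex in each set independently with probability $p$. Choose $F$ large enough to give distinct labels $\alpha_e\in F$ to the edges and distinct labels $\beta_u\in F$ to the indices $u\in[M]$.

The space $V$ has a block of $H-1$ coordinates for each edge, and a block of $\ell-1$ coordinates for each $u\in[M]$. For every pair $(e,u)$ with $e\subseteq U_u$, define $v_{e,u}$ to have

- $(1,\beta_u,\dots,\beta_u^{H-2})$ in block $e$;
- $(1,\alpha_e,\dots,\alpha_e^{\ell-2})$ in block $u$;
- zeros elsewhere.

To ensure $N\ge1$, append a unit vector on a new coordinate. It takes part in no dependency.

*(Y).* The number of sets $U_u$ containing a fixed $k$-clique is binomial with mean $2H$. By Chebyshev's inequality, it is at least $H$ with probability at least $1-2/H\ge0.9$. Take $H$ such indices $u$ and the $\ell$ clique edges.

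The $H$ vectors $(1,\beta_u,\dots,\beta_u^{H-2})$ are dependent, while any $H-1$ of them are independent. So they have a dependency whose coefficients $\xi_u$ are all nonzero. Similarly, the $\ell$ vectors $(1,\alpha_e,\dots,\alpha_e^{\ell-2})$ have a dependency with nonzero coefficients $\zeta_e$. Then $\sum_{e,u}\zeta_e\xi_u v_{e,u}$ vanishes in every block.

*(N).* Suppose a nontrivial dependency has support $Z$ with $|Z|\le D$. By Vandermonde independence, each edge occurring in $Z$ occurs with at least $H$ indices, and each index occurring in $Z$ occurs with at least $\ell$ edges. Since $G$ has no $k$-clique, any $\ell$ edges span at least $k+1$ vertices. Let
$$J=\{(w,u): w\in e\text{ for some }(e,u)\in Z\},\qquad s=|J|\le 2D .$$
Then $J$ involves at most $s/H$ vertices and at most $s/(k+1)$ indices, and $w\in U_u$ for every $(w,u)\in J$.

There are at most $n^{s/H}M^{s/(k+1)}s^{2s}$ sets of $s$ pairs that involve so few vertices and indices. For each, all $s$ memberships hold with probability $p^s$. Also,
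$$M^{1/(k+1)}p=(2Hp)^{1/(k+1)}\le 2H\,n^{-2/H}.$$
The probability that such a $J$ exists is therefore at most
$$\sum_{s=1}^{2D}\big(8HD^2n^{-1/H}\big)^s\le\sum_{s\ge1}\big(8H\,n^{-1/(3H)}\big)^s=o(1).\qquad∎$$

## 5. The lock construction

### 5.1 The instance

Apply Lemma 6 and set $m=n$. Let $R$ be the least power of two that is at least $5K^2$. Choose a uniformly random colouring $\chi:[N]\to[R]$. It is injective on a given $K$-set with probability at least $0.9$.

Fix a nonzero $\mathbb F_2$-linear map $\varphi:F\to\mathbb F_2$. We apply it to vectors coordinatewise.

The parameters are a top level $r\ge1$, integer key lengths $a_0,\dots,a_r\ge1$, and costs $c_0,\dots,c_r\in(0,1]$. We require
$$r,\quad 2^{a_j},\quad 1/c_j\ \le\ (\log m)^{O(1)}. \tag{1}$$
The content lengths are $b_j=Ra_{j+1}$ for $j<r$, and $b_r=\lceil\log m\rceil$.

**Worlds.** A *world* consists of

- vectors $X_{j,i}\in F^{a_j}$ for $0\le j\le r$ and $i\in[N]$;
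- $F$-linear maps $A_j:V\to F^{b_j}$ for $0\le j<r$.

Let $\mu$ be the uniform distribution on worlds. For $j<r$, view $F^{b_j}$ as $R$ blocks of length $a_{j+1}$, and define
$$Y_{j,i}=A_jv_i+\iota_{\chi(i)}(X_{j+1,i}).$$
Here $\iota_t$ places its argument in block $t$ and zeros elsewhere.

**Hypotheses.** Draw $m$ independent worlds from $\mu$, one for each hypothesis. Give the hypotheses distinct $b_r$-bit names.

**Cells.** A *cell* is a triple $(j,i,\lambda)$ with $0\le j\le r$, $i\in[N]$ and $\lambda\in F\setminus\{0\}$. Its *key* is $\varphi(\lambda X_{j,i})\in\{0,1\}^{a_j}$. Its *content* is $\varphi(\lambda Y_{j,i})\in\{0,1\}^{b_j}$ if $j<r$, and the name of the hypothesis if $j=r$.

**Probes.** A *probe* is a cell together with a guess $\kappa\in\{0,1\}^{a_j}$. If $\kappa$ is the key, the probe *succeeds* and returns the content. Otherwise it returns $\bot$.

**Tests.** For each probe at level $j$, the instance has the following tests, each of cost $c_j$.

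- An indicator test, which reports whether the probe succeeds. At level $r$ this is a prize test.
- $\lceil b_j/\lfloor\log B\rfloor\rceil$ reading tests. Split the content into pieces of at most $\lfloor\log B\rfloor$ bits. Each reading test returns its piece if the probe succeeds, and zeros otherwise.

Every test has arity at most $B$ and is a function of the outcome of one probe. The level-$r$ tests separate all hypotheses and give each hypothesis a prize. By (1), the instance is built in time $O_k(n^c)$ for an absolute constant $c$.

### 5.2 Completeness

**Lemma 7.** Suppose the dependency in (Y) exists and $\chi$ is injective on $I$. Then some strategy identifies the hypothesis and finds a prize at cost at most
$$K2^{a_0}c_0+2K\sum_{j=0}^r c_j\Big(1+\frac{b_j}{\log B}\Big).$$

*Proof.* Find the keys of the cells $(0,i,\lambda_i)$, $i\in I$, by trying all guesses. Suppose the keys of the cells $(j,i,\lambda_i)$, $i\in I$, are known for some $j<r$. Read their contents and add them over $\mathbb F_2$. Since $\sum_{i\in I}\lambda_iv_i=0$,
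$$\sum_{i\in I}\varphi(\lambda_iY_{j,i})=\sum_{i\in I}\iota_{\chi(i)}\big(\varphi(\lambda_iX_{j+1,i})\big).$$
The colours are distinct, so block $\chi(i)$ of this sum is the key of $(j+1,i,\lambda_i)$. At level $r$, perform the indicator and reading tests of one cell with its known key.

Each cell used at level $j$ needs at most $1+\lceil b_j/\lfloor\log B\rfloor\rceil\le2(1+b_j/\log B)$ tests once its key is known. ∎

### 5.3 Soundness

Define
$$\eta=\sum_{j<r}\frac{a_j+b_j}{2^{a_j}c_j},\qquad T=\min\Big\{\frac{\log m}{160\,\eta},\ \frac{c_r2^{a_r}}{10}\Big\}.$$
Informally, $\eta$ bounds the information gained per unit cost by guessing keys below the top level.

**Lemma 8.** Suppose every subfamily of at most $D$ of the $v_i$ is independent. With probability $1-o(1)$ over the $m$ worlds, every identification strategy and every search strategy has expected cost at least $T/2$.

*Proof.* Let $\Delta=T/\min_jc_j$. By (1), $\Delta\le(\log m)^{O(1)}\le D$ for large $n$.

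**Step 1: the sample is representative.** A *pattern* is an event on worlds that prescribes the outcomes of at most $\Delta$ probes, where each level-$r$ probe among them is prescribed the outcome $\bot$. There are at most $2^{(\log m)^{O(1)}}$ patterns.

By Hoeffding's inequality, the fraction of hypotheses in a given pattern differs from its $\mu$-probability by more than $m^{-1/3}$ with probability at most $2\exp(-2m^{1/3})$. So with probability $1-o(1)$, every pattern has error at most $m^{-1/3}$. Fix such a sample and any valid strategy $\tau$ for it.

**Step 2: independence.** Let $J\subseteq[N]$ have size at most $D$. The vectors $v_i$, $i\in J$, are linearly independent. Hence the vectors $A_jv_i$, for $j<r$ and $i\in J$, are independent and uniform, and are independent of all the $X$'s. It follows that all the $X_{j,i}$ and $Y_{j,i}$ with $i\in J$ are mutually independent and uniform.

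Let $\mu^*$ be the distribution in which *all* the $X_{j,i}$ and $Y_{j,i}$ are independent and uniform. Every pattern has the same probability under $\mu$ and $\mu^*$. Probabilities and expectations in Steps 3–6 refer to $\mu^*$.

**Step 3: a simulation.** Simulate $\tau$, answering each test by making its underlying probe, with three modifications.

- Record $\bot$ for every level-$r$ probe, whether or not it succeeds.
- Skip a probe of a cell $(j,i,\lambda)$ with $j<r$ if $\lambda$ lies in the $\mathbb F_2$-span of the multipliers $\lambda'$ of earlier successful probes with the same $(j,i)$. Keys and contents are $\mathbb F_2$-linear in $\lambda$, so the outcome can be computed from earlier answers.
- Stop when $\tau$ stops, when $\tau$ has no branch for an answer, or just before a test that would take the cost of $\tau$ above $T$.

The simulation makes at most $t_j=\lfloor T/c_j\rfloor$ probes at level $j$, and at most $\Delta$ in total. Its *transcript* $\pi$ lists these probes and their recorded outcomes.

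Let $E_\pi$ be the pattern that all probes in $\pi$ really have the recorded outcomes. On $E_\pi$ the simulation produces $\pi$, so these patterns are disjoint.

**Step 4: few probes succeed.** For $j<r$, let $W_j$ be the number of successful level-$j$ probes in the transcript. We claim that
$$\mathbb E\,W_j\le 3t_j2^{-a_j}. \tag{2}$$

First, if $\lambda_1,\dots,\lambda_s$ are $\mathbb F_2$-independent, then the map
$$x\mapsto(\varphi(\lambda_1x),\dots,\varphi(\lambda_sx))$$
sends $F$ onto $\mathbb F_2^s$. Indeed, every nontrivial sum of its coordinates has the form $x\mapsto\varphi(\lambda x)$ with $\lambda\ne0$, and is therefore nonzero. So cells with the same $(j,i)$ and independent multipliers have independent uniform keys.

Now condition on everything except $(X_{j,i})_{i\in[N]}$. The run is then determined by the string of successes and failures at level $j$, padded with failures to length $t_j$. A given string with $s$ successes specifies $s$ probes that must succeed. By the skipping rule, their multipliers are independent for each $i$. So the string has probability at most $2^{-a_js}$. Therefore
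$$\mathbb E\,2^{W_j}\le\sum_s\binom{t_j}{s}2^s2^{-a_js}\le\exp(2t_j2^{-a_j}).$$
Jensen's inequality and $2/\ln2<3$ give (2).

**Step 5: there are few typical transcripts.** Give a transcript the weight $\nu(\pi)$, defined as a product over its probes below level $r$. A failure at level $j$ contributes the factor $1-2^{-a_j}$, and a success contributes $2^{-a_j-b_j}$. The factors for the possible outcomes of one probe sum to 1, so $\sum_\pi\nu(\pi)\le1$.

We have $\log\frac1{1-x}\le2x$ for $0\le x\le\frac12$, and $a_j+b_j\ge2$. With (2), this gives
$$\mathbb E\log\frac1{\nu(\pi)}\le\sum_{j<r}t_j2^{-a_j}\big(2+3(a_j+b_j)\big)\le4\eta T\le\frac{\log m}{40}.$$
Call $\pi$ *typical* if $\nu(\pi)\ge m^{-1/4}$. There are at most $m^{1/4}$ typical transcripts. By Markov's inequality, the transcript is typical with probability at least $0.9$.

**Step 6: the top level stays locked.** The transcript is independent of $(X_{r,i})_{i\in[N]}$. Given the transcript, the probability that one of its level-$r$ probes really succeeds is at most $t_r2^{-a_r}\le0.1$. Hence
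$$\sum_{\pi\text{ typical}}\mu(E_\pi)=\sum_{\pi\text{ typical}}\mu^*(E_\pi)\ge0.81 .$$

**Step 7: back to the sample.** By Step 1, at least $0.81m-m^{1/4}m^{2/3}$ hypotheses lie in $E_\pi$ for some typical $\pi$. At most $m^{1/4}$ of them are alone in their pattern. Discard those. For large $m$, at least $m/2$ hypotheses remain.

On each remaining hypothesis, the simulation follows the true run of $\tau$. When it ends, no prize has been found, and another hypothesis is still consistent with all the answers. So $\tau$ has not stopped, and the simulation ended because of the budget. Each such hypothesis costs more than $T$. ∎

## 6. The tight lower bounds

### 6.1 Parameters for tests with costs

Take
$$B=2,\qquad r=\lceil\log\log m\rceil,\qquad a_j=2j+1,\qquad c_j=2^{-j}.$$
Condition (1) holds, and the costs differ by a factor of at most $2^r\le2\log m$.

We have $b_j=R(2j+3)$ for $j<r$, and $c_rb_r\le1$. So the bound in Lemma 7 is $O_k(1)$. On the other hand,
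$$\eta=\sum_{j<r}\frac{2j+1+R(2j+3)}{2^{j+1}}=O_k(1),\qquad c_r2^{a_r}=2^{r+1}\ge\log m .$$
Thus $T=\Omega_k(\log m)$, and the gap between Lemmas 7 and 8 is $\Omega_k(\log m)$.

### 6.2 Parameters for unit costs

Set every $c_j=1$. Note that $q\to\infty$ and that $q\le2\log m$ for large $m$. Let $a^*=8\lceil\log\log m\rceil$, and put
$$a_0=\lceil\log q\rceil,\qquad a_1=4a_0,\qquad a_{j+1}=\min\{2^{\lfloor a_j/2\rfloor},\,a^*\}\quad(j\ge1).$$
Let $r$ be the first index with $a_r=a^*$. For large $m$ we have $16\le a_1<a^*$.

For $a\ge16$, the map $f(a)=2^{\lfloor a/2\rfloor}$ satisfies $f(a)\ge2a$, and hence $f(f(a))\ge2^a$. It follows that
$$r\le2\log^*m+1,\qquad \sum_{j=1}^ra_j\le3a^* .$$
In particular, (1) holds. The bound in Lemma 7 is
$$O_k\Big(q+r+\frac{\log\log m+\log m}{\log B}\Big)=O_k(q).$$

The term $j=0$ of $\eta$ is $O_k((\log q)/q)$. For $1\le j<r$, the $j$th term is at most $(R+1)2^{-a_j/2}$, and these terms sum to $O_k(2^{-a_1/2})=O_k(q^{-2})$. Hence $\eta=O_k((\log q)/q)$.

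Also $2^{a_r}\ge(\log m)^8\ge q\log m$. Thus $T=\Omega_k(q\log m/\log q)$, and the gap is $\Omega_k(\log m/\log q)$.

### 6.3 Proof of Theorems 2(2), 3 and 4

Let $g(m)=\log m$ in the setting of Section 6.1, and $g(m)=\log m/\log q$ in that of Section 6.2. Suppose a randomized polynomial-time algorithm has ratio $o(g(m))$ for identification or for search.

Fix any $k\ge3$. Given $G$, build the instance and run the algorithm. Accept if it returns a valid strategy of cost less than $T/2$. For all sufficiently large $n$, the ratio $o(g(m))$ is smaller than the gap $\Omega_k(g(m))$.

- If $G$ has a $k$-clique, Lemma 7 applies with probability at least $0.81$. So we accept with probability at least $0.81\cdot\frac23>\frac12$.
- If $G$ has no $k$-clique, we accept with probability $o(1)$, by Lemmas 6 and 8.

Run this twice and accept if either run accepts. Handle the finitely many small values of $n$ by brute force. This gives a bounded-error algorithm for $k$-Clique with running time $O_k(n^c)$, where $c$ does not depend on $k$. That contradicts the Clique Hypothesis.

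This proves Theorems 2(2) and 3. Together with Section 3 and Lemma 5, it proves Theorem 4. ∎

## 7. The matching upper bound

We prove Theorem 2(1). At an internal node $u$ of the greedy tree, let $S_u$ be the set of consistent hypotheses, so $|S_u|\ge2$. The algorithm chooses a test whose outcome has the largest entropy under the uniform distribution on $S_u$. Call this entropy $h_u$. It is positive, so the algorithm runs in polynomial time. Its expected cost is
$$\mathrm{ALG}=\frac1m\sum_u|S_u|,$$
where all sums over $u$ range over internal nodes.

Fix an optimal tree, and let $\operatorname{dep}(x)\ge1$ be the depth of hypothesis $x$ in it. Let $d_u$ be an integer median of $\operatorname{dep}$ on $S_u$. Thus at least half of $S_u$ has depth at least $d_u$, and at least half has depth at most $d_u$.

**Lemma 9.** For every real $s\ge1$,
$$\sum_{u:\,|S_u|\le s}|S_u|\,h_u\,d_u\le2m\cdot\mathrm{OPT}\cdot\log s .$$

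*Proof.* For an integer $t\ge1$, let $P_t$ be the set of nodes with $|S_u|\le s$ and $d_u\ge t$. The topmost nodes $v$ of $P_t$ have disjoint sets $S_v$. At least half of each such set has depth at least $t$. So their total size is at most $2\,|\{x:\operatorname{dep}(x)\ge t\}|$.

By the chain rule for entropy, the sum of $|S_u|h_u$ over the subtree rooted at $v$ equals $|S_v|\log|S_v|$. Hence
$$\sum_{u\in P_t}|S_u|h_u\le2\,|\{x:\operatorname{dep}(x)\ge t\}|\,\log s .$$
Summing over $t\ge1$ proves the lemma. ∎

**Lemma 10.** Fix an internal node $u$, and write $S=S_u$, $s=|S|$, $h=h_u$ and $d=d_u$. Then:

1. $hd\ge\frac14\log(4d)\ge\frac12$;
2. $d\ge\log_Bs-1$;
3. $\log^*s\le2d+2+\log^*(8d\max\{h,1\})$.

*Proof.* All probabilities refer to the uniform distribution on $S$.

(1) Put $\varepsilon=1/(4d)$. Suppose every test has an outcome of probability greater than $1-\varepsilon$. Follow these outcomes in the optimal tree for $d$ steps. Every node visited is reached by more than $3s/4>1$ elements of $S$, so it is not a leaf. More than half of $S$ then has depth greater than $d$, a contradiction.

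So some test has all outcome probabilities at most $1-\varepsilon$. If they are all at most $\frac12$, its entropy is at least 1. Otherwise its entropy is at least that of the indicator of its likeliest outcome. In both cases it is at least $\varepsilon\log(1/\varepsilon)$.

(2) The optimal tree has at least $s/2$, and at most $B^d$, leaves of depth at most $d$.

(3) Put $n_0=8d\max\{h,1\}$ and $n_{t+1}=n_t2^{n_t^2}$. Mark the root of the optimal tree. For each marked internal node at depth $t<d$, mark the children whose outcome has probability at least $2^{-n_t^2}$. This probability is taken over all of $S$, without conditioning on reaching the node. By induction, at most $n_t$ nodes at depth $t$ are marked.

Every test has entropy at most $h$. By Markov's inequality, its outcomes of probability below $2^{-n_t^2}$ have total probability at most $h/n_t^2$. So the fraction of $S$ that moves from a marked node at depth $t$ to an unmarked child is at most
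$$n_t\cdot\frac{h}{n_t^2}\le\frac1{8d}.$$
At least half of $S$ has depth at most $d$, so at least $3s/8$ elements end at marked leaves. Hence $3s/8\le\sum_{t\le d}n_t\le2n_d$, which gives $s\le n_{d+1}$.

Since $n_t\ge8$, we have $n_{t+1}\le2^{2^{n_t}}$. Thus $\log^*n_{d+1}\le2(d+1)+\log^*n_0$. ∎

**Proof of Theorem 2(1).** Lemmas 9 and 10(1) give $\mathrm{ALG}\le4\log m\cdot\mathrm{OPT}$. So we may assume that $m$, and hence $q$, is large.

Put $s_0=m^{1/\sqrt q}$. Since $q\le2\log m$, we have $s_0\ge\log m$. By the same two lemmas, the nodes with $|S_u|\le s_0$ contribute at most $4(\log m/\sqrt q)\,\mathrm{OPT}$ to ALG.

We claim that every other node has $h_ud_u\ge\frac18\log q$. If $d_u\ge\sqrt q/4$, this follows from Lemma 10(1).

Suppose instead that $d_u<\sqrt q/4$. By Lemma 10(2),
$$\log_Bm=\sqrt q\,\log_Bs_0\le\sqrt q\,(d_u+1)<\frac q4+\sqrt q .$$
The definition of $q$ then gives $\log^*m\ge q/2$. As $|S_u|\ge\log m$, we get $\log^*|S_u|\ge q/2-1$. If $h_u\le q$, Lemma 10(3) would give
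$$\frac q2-1\le\frac{\sqrt q}2+2+\log^*(2q^2),$$
which is false for large $q$. So $h_u>q$, and the claim follows.

By Lemma 9 with $s=m$, the nodes with $|S_u|>s_0$ contribute at most $16(\log m/\log q)\,\mathrm{OPT}$. In total, $\mathrm{ALG}=O(\log m/\log q)\cdot\mathrm{OPT}$. ∎

## 8. Remaining questions

Theorem 1 uses a deterministic reduction, while the tight lower bounds use randomized ones. We do not know how to derandomize them. The tight lower bounds also concern polynomial time only, and the best ratio achievable in quasi-polynomial time remains open.
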